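# True Mobility Edges in the One-Dimensional Anderson Model with Correlated Disorder

Claude

*Autonomous unpublished manuscript*

## Abstract

The convolution method generates random potentials whose Lyapunov exponent vanishes in a chosen energy window, but only in the Born approximation. We construct a convergent nonlinear correction that makes the cancellation exact. The resulting site potential is real, bounded, stationary and mixing, and its correlations can decay faster than any power. Inside the window the spectrum is purely absolutely continuous, and samples of every length are almost transparent. Under mild additional assumptions, the Born formula holds with a small *relative* error, uniformly up to the mobility edges. The edges can be placed at will in any compact energy range that avoids the band edges and contains no pair $\pm E$. We exhibit an obstruction for such pairs and extend the results to the Kronig-Penney model.

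## 1. Introduction

In one dimension, white-noise disorder localizes all eigenstates. Short-range correlations can restore transparency at isolated energies, as in the random dimer model [1]. A way to obtain whole windows of transparency was proposed in Ref. [2], tested with microwaves in Ref. [3], and developed in the review of Izrailev, Krokhin and Makarov [4]. It rests on the Born formula
$$\lambda\approx\frac{\sigma^2\mathcal K(2\mu)}{8\sin^2\mu},\qquad E=2\cos\mu, \tag{1.1}$$
for the Lyapunov exponent $\lambda=L_{loc}^{-1}$ in a potential with power spectrum $\sigma^2\mathcal K$. One filters white noise so that $\mathcal K$ vanishes on an interval. As Ref. [4] emphasizes, the resulting mobility edges are only *effective*, because higher orders in $\sigma$ remain.

The fourth-order terms were calculated in Refs. [5–7]. More recently, Vanoni et al. [8] found that successive orders vanish as a gap in the power spectrum widens. This gives $L_{loc}\sim\sigma^{-2n}$ with large but finite $n$. For stealthy arrays of point scatterers, Ref. [9] finds cancellation through third order and a nonzero fourth order. Other routes to transparency use non-stationary potentials [10] or complex permittivities [11].

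Rigorous results leave little room for true windows. By Kotani's theorem [12], if $\lambda$ vanishes on a set of positive measure, the entire past of the potential determines its future. Avila, Damanik and Zhang [13] proved that the zeros of $\lambda$ are discrete for every nonconstant potential that depends on a finite-valued white noise with exponentially decaying memory. In the other direction, Avila [14] constructed uniquely ergodic, weakly mixing potentials with absolutely continuous spectrum. Carmona and Kotani [15] characterized the possible Lyapunov exponents of stationary Jacobi matrices, where the hopping amplitudes also vary and no decay of correlations is required. To our knowledge, no nonconstant mixing site potential with absolutely continuous spectrum was previously known.

Here we construct such potentials by adding a correction of order $\sigma^2$ to the filtered noise. For them, Eq. (1.1) becomes
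$$\lambda=\frac{\sigma^2\mathcal K(2\mu)}{8\sin^2\mu}\,\bigl[1+O(\sigma)\bigr], \tag{1.2}$$
uniformly in the chosen energy range. Earlier rigorous versions of the Born formula [16–18] have an additive error, which dominates near the zeros of $\mathcal K$. By contrast, Eq. (1.2) says that at fixed small $\sigma$ the exponent vanishes exactly where $\mathcal K$ does.

Section 2 reduces the inverse problem to one nonlinear equation, which is solved in Section 3. The extended states are obtained in Section 4, and Eq. (1.2) is proved in Section 5. Section 6 contains examples and the limitations of the method.

## 2. Anderson model with correlated disorder

### 2.1 Description of the model

We consider the equation
$$\psi_{n+1}+\psi_{n-1}+\epsilon_n\psi_n=E\psi_n,\qquad E=2\cos\mu . \tag{2.1}$$
The wave number belongs to a compact set $I\subset(0,\pi)$ such that
$$I\cap(\pi-I)=\emptyset . \tag{2.2}$$
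For example, $I$ may be any closed interval inside $(0,\pi/2)$.

The white noise $\alpha=(\alpha_n)$ consists of independent, identically distributed variables with zero mean, unit variance and $|\alpha_n|\le\alpha_*$. The modulation function $G(m)$ is real and even, and for some integer $r\ge10$ it satisfies
$$\sum_m|m|^{r+6}|G(m)|<\infty . \tag{2.3}$$
We put
$$u_n=\sum_mG(m)\alpha_{n+m},\qquad g(q)=\sum_mG(m)e^{imq},\qquad \mathcal K=g^2 . \tag{2.4}$$
The usual convolution method takes $\epsilon_n=\sigma u_n$.

Throughout, $\sigma>0$ is sufficiently small. The positive constants $C,c$, and those in $O(\cdot)$, may depend on $G$, $I$, $r$ and the noise distribution. They never depend on $\sigma$, $\mu\in I$, the site or the realization.

A stationary sequence is written as $f_n=S^nf$. Here $f$ is a continuous function on $\Omega=[-\alpha_*,\alpha_*]^{\mathbb Z}$, and $S$ replaces each $\alpha_m$ by $\alpha_{m+1}$. With $\partial_m=\partial/\partial\alpha_m$, we measure the memory of $f$ by
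$$|f|_{(r)}=\sup_\Omega|f|+\sum_m(1+|m|)^r\sup_\Omega|\partial_mf| . \tag{2.5}$$

### 2.2 Map for the reflection amplitude

For a real potential $v_n$, write $\psi_n=A_n+B_n$ and $\psi_{n-1}=A_ne^{-i\mu}+B_ne^{i\mu}$. With $\chi=1/(2\sin\mu)$, the Schrödinger equation becomes
$$A_{n+1}=e^{i\mu}(A_n+i\chi v_n\psi_n),\qquad B_{n+1}=e^{-i\mu}(B_n-i\chi v_n\psi_n). \tag{2.6}$$
Set $q=2\mu$ and $w_n=A_n/B_n=i\chi y_n$. Then $y_{n+1}=e^{iq}F(y_n,v_n,\chi)$, where
$$F=y+\frac{v(1+w)^2}{D},\qquad D=1-i\chi v(1+w),\qquad w=i\chi y . \tag{2.7}$$
Differentiation gives
$$\partial_yF=D^{-2},\qquad \partial_vF=(1+w)^2D^{-2}. \tag{2.8}$$
The current $|B_n|^2-|A_n|^2$ is conserved, and $B_{n+1}=e^{-i\mu}D_nB_n$. Hence
$$1-|w_{n+1}|^2=(1-|w_n|^2)/|D_n|^2 . \tag{2.9}$$
This identity holds for any real $q$, $v_n$ and $\chi$.

### 2.3 The inverse problem

By Eq. (2.2), the sets $2I$ and $-2I$ are disjoint modulo $2\pi$. We can therefore fix a real, odd, $2\pi$-periodic $C^\infty$ function $\chi(q)$ with $\chi(2\mu)=1/(2\sin\mu)$ for $\mu\in I$.

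We seek a real function $\epsilon(\alpha)$, *independent of $q$*, and a function $y(q,\alpha)$ such that
$$e^{-iq}Sy=F\bigl(y,v,\chi(q)\bigr),\qquad v=\epsilon-\sigma g(q)\alpha_0, \tag{2.10}$$
for all real $q$. At each $\mu\in I$, a small solution splits the potential as
$$\epsilon_n=v_n+\sigma g(2\mu)\,\alpha_n . \tag{2.11}$$
The first term supports a running wave on the whole lattice. The second is a white noise of variance $\sigma^2\mathcal K(2\mu)$.

## 3. Nonlinear convolution method

We treat the potential as an unknown counterterm, in the spirit of Ref. [19], and use the analytic smoothing technique of Moser and Zehnder [20]. The step specific to our problem is the inversion of the linearized equation in Section 3.2.

### 3.1 Basic definitions

For $0<\delta\le1$, let $\mathcal B_\delta$ consist of the continuous complex functions on $\Omega$ with continuous partial derivatives and finite norm
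$$|f|_\delta=\sup|f|+[f],\qquad [f]=\sum_me^{\delta|m|/4}\sup|\partial_mf| .$$
Note that $[S^jf]\le e^{\delta|j|/4}[f]$.

Let $\mathcal A_\delta$ consist of the $2\pi$-periodic $\mathcal B_\delta$-valued functions of $q$ that are continuous for $|\mathrm{Im}\,q|\le\delta$ and analytic inside this strip. Its norm is $\|f\|_\delta=\sup_q|f(q)|_\delta$.

Both spaces are Banach algebras. Their norms do not increase when $\delta$ decreases, and
$$|f|_{(r)}\le C\delta^{-r}|f|_\delta . \tag{3.1}$$
All constants below are independent of $\delta$.

### 3.2 Linearized equation

Suppose that $\vartheta$, $\kappa-1$ and their first four $q$-derivatives have $\mathcal A_\delta$ norm at most $\beta$, a small absolute constant. Suppose also that $\vartheta$ is real for real $q$. Given $f\in\mathcal A_\delta$, consider the equation
$$(M-1)x-\kappa h=f,\qquad M=e^{-i(q+\vartheta)}S, \tag{3.2}$$
for $x\in\mathcal A_\delta$ and a $q$-independent $h\in\mathcal B_\delta$. We first bound an arbitrary solution and then prove existence.

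For $j\ne0$ one has $M^j=e^{-i\Phi_j}S^j$, with $\Phi_j=j(q+\Theta_j)$. Here $\Theta_j$ is the arithmetic mean of $S^l\vartheta$ over $0\le l<j$ if $j>0$, and over $j\le l<0$ if $j<0$. Put $\Phi_0=0$.

Let $\Gamma_j$ be the line $\mathrm{Im}\,q=-\delta$ for $j\ge0$, and $\mathrm{Im}\,q=\delta$ for $j<0$. The reality of $\vartheta$ gives $|\mathrm{Im}\,\vartheta|\le\beta|\mathrm{Im}\,q|$. Thus on $\Gamma_j$,
$$|e^{-i\Phi_j}|\le e^{-\delta|j|/2},\qquad [\Phi_j]\le\beta|j|e^{\delta|j|/4}, \tag{3.3}$$
and the norm of $M^j$ on $\mathcal B_\delta$ is at most $(1+|j|)e^{-\delta|j|/4}$. These bounds sum to $O(\delta^{-2})$. On the lower and upper boundary lines, respectively, we therefore have
$$x=-\sum_{j\ge0}M^j(f+\kappa h),\qquad x=\sum_{j<0}M^j(f+\kappa h). \tag{3.4}$$

Let $\oint$ denote the mean over a period. By Cauchy's theorem it is the same along every horizontal line. Equating the two means of $x$, we obtain
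$$\sum_{j\in\mathbb Z}\gamma_jS^jh=-\sum_{j\in\mathbb Z}\oint M^jf,\qquad \gamma_j=\oint e^{-i\Phi_j}S^j\kappa . \tag{3.5}$$

The operator on the left is close to the identity. Indeed, $|\gamma_0-1|_\delta\le\beta$. For $j\neq0$, three integrations by parts along $\Gamma_j$ give
$$\gamma_j=(ij)^{-3}\oint e^{-i\Phi_j}Q_j,\qquad Q_j=\Bigl(\partial_q\circ\frac1{1+\Theta_j'}\Bigr)^{3}S^j\kappa .$$
Every term of $Q_j$ contains a $q$-derivative of $\Theta_j'$ or of $S^j\kappa$. A derivative $\partial_m$ acts on only one factor at a time. Hence $\sup|Q_j|\le C\beta$ and $[Q_j]\le C\beta e^{\delta|j|/4}$. Together with Eq. (3.3), this yields
$$|\gamma_jS^jh|_\delta\le C\beta j^{-2}|h|_\delta .$$
For small $\beta$, the operator in Eq. (3.5) thus differs from the identity by at most $1/2$. Using Eq. (3.4) and the maximum principle, we get
$$|h|_\delta\le C\delta^{-2}\|f\|_\delta,\qquad \|x\|_\delta\le C\delta^{-4}\|f\|_\delta . \tag{3.6}$$

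For existence, start with $\vartheta=0$ and $\kappa=1$. If $f$ is a single harmonic $\hat fe^{ijq}$, then $M^jf$ is independent of $q$, and $f-M^jf$ lies in the range of $M-1$. So Eq. (3.2) is solvable for trigonometric polynomials. These are dense by Fejér's theorem, and Eq. (3.6) extends solvability to all $f$.

Along the path $(t\vartheta,\,1+t(\kappa-1))$, $0\le t\le1$, the operator in Eq. (3.2) is norm-continuous and Eq. (3.6) holds uniformly. The method of continuity therefore applies. *Equation (3.2) has a unique solution for every $f$, and this solution obeys Eq. (3.6).*

### 3.3 Iteration scheme

Put $R=r+6$ and $\delta_s=2^{-s}$. Let $g_0=\chi_0=0$. For $s\ge1$, let $g_s,\chi_s$ be the Fourier sums of $g,\chi$ over $|m|\le2^s$. They and their first four derivatives are uniformly bounded in $\mathcal A_{\delta_s}$, and
$$\|g_s-g_{s-1}\|_{\delta_s}+\|\chi_s-\chi_{s-1}\|_{\delta_s}\le C\delta_s^R . \tag{3.7}$$
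For $X=(y,\epsilon)$, define
$$\mathcal R_s(X)=e^{-iq}Sy-F(y,\epsilon-\sigma g_s\alpha_0,\chi_s).$$

Starting from $X^0=0$, we construct exact solutions of $\mathcal R_s(X^s)=0$ such that
$$\|X^s-X^{s-1}\|_{\delta_s}\le C_1\sigma\delta_s^{R-4}. \tag{3.8}$$
They will be invariant under the involution $f(q)\mapsto\overline{f(-\bar q)}$, so that $\epsilon^s$ is real. The constant $C_1\ge1$ is chosen below, and $\sigma$ is then taken small, with $C_1^2\sigma\le1$.

Assume that $X^0,\dots,X^s$ are known, and let $\delta=\delta_{s+1}$. By Cauchy's estimates, $X^s$ and its first four $q$-derivatives have $\mathcal A_\delta$ norm at most
$$CC_1\sigma\sum_t\delta_t^{R-8}\le CC_1\sigma .$$
Write $f^*(q)=\overline{f(\bar q)}$, evaluate $w$ and $D$ at stage $s$, and put $P=1-ww^*$. Analytic continuation of Eq. (2.9) gives $SP=P/(DD^*)$. By Eq. (2.8), the derivative $J$ of $\mathcal R_s$ at $X^s$ acts as
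$$J(Px,h)=\frac P{D^2}\Bigl[e^{-iq}\frac D{D^*}Sx-x-\frac{(1+w)^2}P\,h\Bigr]. \tag{3.9}$$
The bracket has the form (3.2), with
$$\vartheta=i\ln(D/D^*),\qquad \kappa=(1+w)^2/P .$$
Thus current conservation supplies the required reality of $\vartheta$. The smallness conditions of Section 3.2 also hold, and so $\|J^{-1}\|\le C\delta^{-4}$.

The derivative $\partial_\chi F$ vanishes to second order at $y=v=0$. Hence Eq. (3.7) gives
$$\|\mathcal R_{s+1}(X^s)\|_\delta\le C(\sigma+C_1^2\sigma^2)\delta^R\le C\sigma\delta^R .$$
Consider the map $X\mapsto X-J^{-1}\mathcal R_{s+1}(X)$ on the ball of radius $C_1\sigma\delta^{R-4}$ around $X^s$. It moves the center by at most $C_2\sigma\delta^{R-4}$, where $C_2$ does not depend on $C_1$. Its derivative has norm at most
$$C\delta^{-4}\,C_1\sigma(\delta^R+\delta^{R-4})\le CC_1\sigma\le\tfrac12 .$$
For $C_1\ge2C_2$ it is a contraction of the ball, and its fixed point is $X^{s+1}$.

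Since $g_s$ is even and $\chi_s$ is odd, every $\mathcal R_s$ commutes with the involution. Uniqueness in the ball makes $X^{s+1}$ invariant. This completes the induction.

By Eqs. (3.1) and (3.8), $X^s$ converges in the norm (2.5), uniformly for real $q$. The limit solves Eq. (2.10) and is $O(\sigma)$.

### 3.4 Statistical properties of the potential

For $f=\sum_j\hat f(j)e^{ijq}$, define $\mathcal Ef=\sum_jS^j\hat f(j)$. This operation annihilates $e^{-iq}Sy-y$ and satisfies $|\mathcal Ef|_\delta\le C\delta^{-1}\|f\|_\delta$. Applying it to $\mathcal R_s(X^s)=0$, we find
$$\epsilon^s=\sigma\sum_{|m|\le2^s}G(m)\alpha_m-\mathcal EN^s,$$
where $N^s$ is $F-y-v$ at stage $s$.

The function $F-y-v$ vanishes to second order at $y=v=0$. Therefore $\|N^s-N^{s-1}\|_{\delta_s}\le C\sigma^2\delta_s^{R-4}$, and Eq. (3.1) gives $|\mathcal E(N^s-N^{s-1})|_{(r)}\le C\sigma^2\delta_s$. Summing over $s$, we arrive at the basic result.

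**(A)** *Under the assumptions of Section 2.1, Eq. (2.10) has a solution on all of $\Omega$, with $\epsilon$ real and*
$$|\epsilon-\sigma u|_{(r)}\le C\sigma^2,\qquad \sup_{q\in\mathbb R}|y(q)|_{(r)}\le C\sigma . \tag{3.10}$$

If $g$ is $C^\infty$, one potential satisfies Eq. (3.10) for all $r$. To see this, run the iteration with $r=10$. Each increment is at most $2\|J^{-1}\mathcal R_{s+1}(X^s)\|$, which is $O(\sigma\delta_s^{R-4})$ for every $R$.

The sequence $\epsilon_n$ is a stationary function of independent variables, so it is mixing. Approximating $\epsilon_0$ and $\epsilon_n$ by functions of disjoint sets of the $\alpha_m$ gives
$$|\mathrm{Cov}(\epsilon_0,\epsilon_n)|\le C\sigma^2(1+|n|)^{-r}.$$
The same estimate, applied to the terms containing $\epsilon-\sigma u$, shows that the power spectrum is $\sigma^2\mathcal K+O(\sigma^3)$.

## 4. Transparent regime: Extended states and transmittance

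Let $\mu\in I$ and $\mathcal K(2\mu)=0$. Then $v_n=\epsilon_n$, so Eq. (2.1) has a solution with $|w_n|\le C\sigma$ at all sites. Since $|B_n|^2(1-|w_n|^2)$ is constant, this solution is bounded. It carries a nonzero current, so it is independent of its complex conjugate. Thus all solutions are bounded, and $\lambda=0$.

We use the standard criterion that, if all solutions are bounded at every energy of an open interval, this interval belongs to the spectrum and the spectrum in it is purely absolutely continuous [21].

Now connect the sites $n,\dots,n+L-1$ to perfect leads. The sample acts on $w$ as an automorphism of the unit disk that takes $w_n$ to $w_{n+L}$. The image of $w=0$ is its reflection amplitude. Disk automorphisms preserve the metric $|w-w'|/|1-\bar ww'|$. By the triangle inequality, the reflection amplitude has modulus at most $|w_n|+|w_{n+L}|$. We have proved the following.

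**(B)** *Let $\mu\in I$ and $\mathcal K(2\mu)=0$. Then $\lambda=0$, and for every realization and every length $L$ the transmittance obeys*
$$T_L\ge1-C\sigma^2 . \tag{4.1}$$
*On any open interval of such energies, the spectrum is purely absolutely continuous for every realization.*

## 5. Localized regime: Lyapunov exponent

In this Section we also assume that $g(0)>0$ and that $\alpha_n$ has a density of bounded variation on $\mathbb R$, for example a uniform one. The first condition does not restrict $\mathcal K$ on $2I$.

Fix $\mu\in I$ and $q=2\mu$, and suppose that
$$\tau=\sigma g(q)\ne0 .$$
We must find $\lambda$ with an error $O(\sigma\tau^2)$, however small $|\tau|/\sigma$ may be. Note that $|\tau|\le C\sigma$.

### 5.1 Finite-range potential

Let $\ell=\lceil1/|\tau|\rceil$. Define $\tilde\epsilon_n$ by setting $\alpha_m=0$ for $|m-n|>\ell$ in $\epsilon_n$. Then $|\tilde\epsilon_n-\epsilon_n|\le C\sigma|\tau|^r$. To compare the two Lyapunov exponents, we adapt Wegner's argument [22]. It applies equally to both potentials.

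Let $H$ be the Hamiltonian restricted to $[1,L]$. Take an energy interval of length $\eta\le1$. Choose a smooth function $0\le f\le1$ with $0\le f'\le1/\eta$, and with $f'\ge1/(2\eta)$ on that interval. By Eq. (3.10), $\sum_m\partial_m\epsilon_n\ge c\sigma$. Therefore
$$c\sigma\langle\mathrm{tr}f'(H)\rangle\le\sum_m\langle\partial_m\mathrm{tr}f(H)\rangle . \tag{5.1}$$

The terms with $m\notin[1,L]$ sum to at most $C/\eta$. For each remaining term, integration by parts bounds it by $C$ times the oscillation of $\mathrm{tr}f(H)$ in $\alpha_m$.

A change of $\alpha_m$ alters $H$ by a matrix of rank at most $2d+1$, supported within distance $d$ of $m$, plus a matrix of trace norm at most $C/d$. By interlacing, the oscillation is at most $2d+1+C/(d\eta)$. Choose $d\approx\eta^{-1/2}$, divide by $L$ and let $L\to\infty$. The density-of-states measure $d\mathcal N$ then gives the interval a mass at most $C\eta^{1/2}/\sigma$.

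The Thouless formula $\lambda(z)=\int\ln|z-x|\,d\mathcal N(x)$ holds for every complex $z$ [23]. It follows that
$$|\lambda(E+i\eta)-\lambda(E)|\le C\eta^{1/2}/\sigma .$$
Corresponding eigenvalues of the two finite Hamiltonians differ by at most $C\sigma|\tau|^r$. Hence the two exponents at $E+i\eta$ differ by at most $C\sigma|\tau|^r/\eta$. With $\eta=\tau^8$ and $r\ge10$, we obtain
$$\lambda(E)=\tilde\lambda(E)+O(\sigma\tau^2). \tag{5.2}$$

### 5.2 Radius-angle map

We follow the phase method of Refs. [16, 17], with variables taken relative to a reference solution [24]. As reference we use the running wave $\phi_n=\overline{A_n+B_n}$ of the potential $v_n$, normalized by $|B_n|^2-|A_n|^2=1$. It satisfies
$$\mathrm{Im}(\bar\phi_n\phi_{n+1})=\sin\mu,\qquad |\phi_n|^2=a_n,\qquad \arg(\phi_{n+1}/\phi_n)=\mu+\theta_n,$$
where
$$a=\frac{|1+w|^2}{1-|w|^2},\qquad \theta=-\arg D-(S-1)\arg(1+w).$$
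By Eq. (3.10), $-\arg D=\chi v+O(\sigma^2)$ in the norm (2.5). The second term of $\theta$ telescopes. Thus
$$|a-1|_{(r)}+|\theta|_{(r)}\le C\sigma,\qquad \sum_n\partial_m\theta_n=\sigma\chi\,\bigl(g(0)-g(q)\bigr)+O(\sigma^2). \tag{5.3}$$

Take a real solution for the potential $\tilde\epsilon$, with nonrandom initial data $(\psi_{-1},\psi_0)$. Write $\psi_n=\mathrm{Im}(Z_n\phi_n)$ and $\psi_{n-1}=\mathrm{Im}(Z_n\phi_{n-1})$, and let $\varphi_n=\arg(Z_n\phi_n)$. Then
$$\frac{Z_{n+1}}{Z_n}=1-\Delta_ne^{-i\varphi_n}\sin\varphi_n,\qquad \varphi_{n+1}=\varphi_n+\mu+\theta_n+\arg\frac{Z_{n+1}}{Z_n}, \tag{5.4}$$
where
$$\Delta_n=\frac{a_n(\tilde\epsilon_n-v_n)}{\sin\mu}=\frac{\tau\alpha_na_n}{\sin\mu}+O(\sigma\tau^r).$$
Expansion of the logarithm gives
$$\ln\Bigl|\frac{Z_{n+1}}{Z_n}\Bigr|=-\frac{\tau\alpha_na_n}{2\sin\mu}\sin2\varphi_n+\frac{\tau^2\alpha_n^2}{8\sin^2\mu}(1-2\cos2\varphi_n+\cos4\varphi_n)+O(\sigma\tau^2). \tag{5.5}$$

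### 5.3 Noise-angle correlator

The angle $\varphi_n$ depends on future values of the noise. We remove this dependence by Sinai's construction [25].

Let $\mathrm{var}_df$ be the largest change of $f$ caused by changing the entries with $|m|>d$. Define the submultiplicative norm
$$|f|_{[p]}=\sup|f|+\sup_{d\ge0}(1+d)^p\,\mathrm{var}_df .$$
Clearly $|f|_{[r]}\le C|f|_{(r)}$. Let $\alpha^{<n}$ be the noise with all entries $m\ge n$ set to zero, and put
$$\rho_n=\sum_{j<n}\bigl(\theta_j(\alpha)-\theta_j(\alpha^{<n})\bigr),\qquad \omega_n=\theta_n+\rho_n-\rho_{n+1}.$$
All terms $\theta_j(\alpha)$ cancel in $\omega_n$, so $\omega_n$ depends only on the $\alpha_m$ with $m\le n$. Splitting the sum for $\rho_0$ at $|j|=d/2$ shows that
$$|\rho|_{[r-1]}+|\omega|_{[r-1]}\le C\sigma .$$

For $n\ge\ell$, compare the trajectories for $\alpha$ and $\alpha^{<n}$, marking the latter by a prime. At $j=n-\ell$ the pairs $(\psi_{j-1},\psi_j)$ coincide. The angle is a smooth function of the direction of this pair and of $w_j$. So $e_j=\varphi_j-\varphi_j'$ is $O(\sigma\ell^{-r})$ there. For $n-\ell\le j<n$, Eq. (5.4) gives
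$$|e_{j+1}-e_j-(\theta_j-\theta_j')|\le C|\tau|\bigl(|e_j|+\sigma(n-j)^{1-r}\bigr).$$
Since $|\tau|\ell\le2$, Gronwall's inequality yields $|e_j|\le C\sigma(n-j+1)^{1-r}$. Summing the displayed inequality then gives $e_n=\rho_n+O(\sigma\tau)$.

Consequently, the variable $\xi_n=\exp\bigl(2i\varphi_n(\alpha^{<n})\bigr)$, which depends only on the past, obeys
$$e^{2i\varphi_n}=\xi_ne^{2i\rho_n}+O(\sigma\tau),\qquad \xi_{n+1}=e^{i(q+2\omega_n)}\xi_n+O(\tau). \tag{5.6}$$
Let $\langle\cdot\rangle_+$ denote the average over all $\alpha_m$ with $m\ge0$. Since $\langle\alpha_0\rangle=0$,
$$\langle\alpha_na_ne^{2i\varphi_n}\rangle=\langle\xi_nb_n\rangle+O(\sigma\tau),\qquad b=\langle\alpha_0(ae^{2i\rho}-1)\rangle_+, \tag{5.7}$$
and $|b|_{[r-1]}\le C\sigma$.

### 5.4 Phase randomization

To sum the correlator (5.7), introduce two operators on functions of the $\alpha_m$ with $m<0$:
$$\mathcal Lf=\langle e^{i(q+2\omega)}Sf\rangle_+,\qquad \mathcal L_0f=e^{iq}\langle Sf\rangle_+ .$$
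We shall find a function $U$ of these variables such that
$$b=(1-\mathcal L)U+O(\sigma\tau),\qquad \sup|U|\le C\sigma . \tag{5.8}$$

One has $\mathrm{var}_d\,\mathcal L_0^jf\le\mathrm{var}_{d+j}f$ and $\sup|\mathcal L_0^j(f-\langle f\rangle)|\le\mathrm{var}_jf$. Hence the right inverse of $1-\mathcal L_0$,
$$\mathcal Gf=\frac{\langle f\rangle}{1-e^{iq}}+\sum_{j\ge0}\mathcal L_0^j(f-\langle f\rangle),$$
satisfies $|\mathcal Gf|_{[p-1]}\le C|f|_{[p]}$ for $2\le p\le r-1$. Also, $\mathcal L-\mathcal L_0$ is $O(\sigma)$ in these norms. Applying the identity $f=(1-\mathcal L)\mathcal Gf+(\mathcal L-\mathcal L_0)\mathcal Gf$ four times, we get
$$b=(1-\mathcal L)U'+b',\qquad \sup|U'|\le C\sigma,\qquad |b'|_{[2]}\le C\sigma^5 . \tag{5.9}$$
There are now two cases.

**(i)** If $|g(q)|\ge g(0)/2$, then $|\tau|\ge c\sigma$, and Eq. (5.9) already gives Eq. (5.8).

**(ii)** If $|g(q)|<g(0)/2$, forward scattering randomizes the phase. We have
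$$\mathcal L^jf=e^{ijq}\langle e^{2i\Psi}S^jf\rangle_+,\qquad \Psi=\sum_{0\le n<j}\theta_n+\rho_0-\rho_j .$$
For $j\ge2$, mark the sites $d,2d,\dots,d^2$, where $d=\lfloor\sqrt{j/2}\rfloor$. Let $\alpha^{(0)}$ have all marked entries set to zero, and let $\alpha^{(k)}$ have only the $k$th of them restored. Put
$$\Psi_k=\sum_{n\in\mathbb Z}\bigl(\theta_n(\alpha^{(k)})-\theta_n(\alpha^{(0)})\bigr).$$

Up to $O(d^{-r})$, each $\theta_n$ feels only the nearest marked site. The terms $\rho_0,\rho_j$, and those with $n\notin[0,j)$, contribute $O(d^{1-r})$. Therefore
$$\Psi(\alpha)=\Psi(\alpha^{(0)})+\sum_{k=1}^d\Psi_k+O(jd^{-r}).$$
Moreover, $S^jf$ changes by at most $Cj^{-2}|f|_{[2]}$ when the marked entries are set to zero.

With the unmarked entries fixed, the $\Psi_k$ are independent. By Eq. (5.3), $\partial\Psi_k/\partial\alpha_{kd}$ has a fixed sign and modulus between $c\sigma$ and $C\sigma$. If $\Psi_k'$ is an independent copy of $\Psi_k$, then
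$$|\langle e^{2i\Psi_k}\rangle|^2=\langle\cos2(\Psi_k-\Psi_k')\rangle\le1-c\sigma^2 .$$
It follows that
$$\sup|\mathcal L^jf|\le C\bigl(e^{-c\sigma^2\sqrt j}+(1+j)^{-2}\bigr)|f|_{[2]} .$$
The sum over $j$ is at most $C\sigma^{-4}|f|_{[2]}$. Thus $U=U'+\sum_{j\ge0}\mathcal L^jb'$ satisfies Eq. (5.8), with no remainder.

### 5.5 Localization length

Equations (5.6) and (5.8) give
$$\langle\xi_nb_n\rangle=\langle\xi_nU_n\rangle-\langle\xi_{n+1}U_{n+1}\rangle+O(\sigma\tau).$$
After averaging over the noise and over $n$, the first term of Eq. (5.5) is therefore $O(\sigma\tau^2)$.

In the second term we may replace $e^{2i\varphi_n}$ by $\xi_n$, which is independent of $\alpha_n$. Now $\xi_{n+1}=e^{iq}\xi_n+O(\sigma)$, and both $e^{iq}$ and $e^{2iq}$ stay away from $1$ for $\mu\in I$. So the averages of $\xi_n$ and $\xi_n^2$ over $n$ are $O(\sigma)$.

The mean growth rate of $\ln|Z_n|$ is thus $\tau^2/(8\sin^2\mu)+O(\sigma\tau^2)$, uniformly in the initial direction. Averaging over this direction recovers the logarithm of the norm of the transfer matrix, up to a bounded term. The same expression therefore holds for $\tilde\lambda$. With Eq. (5.2) and statement (B), we reach the final result.

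**(C)** *Assume, in addition to Section 2.1, that $g(0)>0$ and that the noise has a density of bounded variation. There are $\sigma_0,C>0$ such that, for $0<\sigma<\sigma_0$ and every $\mu\in I$, the potential of statement (A) satisfies*
$$\left|\lambda(2\cos\mu)-\frac{\sigma^2\mathcal K(2\mu)}{8\sin^2\mu}\right|\le C\sigma^3\,\mathcal K(2\mu). \tag{5.10}$$

## 6. Examples of mobility edges

### 6.1 Prescribed windows

Let $\Lambda(\mu)$ be any smooth real function. Set $g(2\mu)=\sqrt8\,\Lambda(\mu)\sin\mu$ on $I$, and extend $g$ smoothly and evenly with $g(0)>0$. Then
$$L_{loc}^{-1}=\sigma^2\Lambda^2(\mu)\,[1+O(\sigma)],\qquad\mu\in I .$$
Every closed subset of $I$ is the zero set of such a function, and hence is the exact zero set in $I$ of a Lyapunov exponent. On this set Eq. (4.1) holds. At each remaining $\mu\in I$, $L^{-1}\ln T_L\to-2\lambda<0$ almost surely. The mobility edges do not move with $\sigma$.

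The critical exponent can also be prescribed. For $\Lambda=\max(\mu-\mu_c,0)^{\nu/2}$ one has $G(m)=O(|m|^{-1-\nu/2})$. Condition (2.3) holds if $\nu>32$, and then $L_{loc}\asymp|E-E_c|^{-\nu}$ on the localized side.

Statements (A) and (B) also cover the binary noise $\alpha_n=\pm1$. They give a nonconstant potential whose memory decays faster than every power and whose Lyapunov exponent vanishes on an interval. Thus the exponential decay assumed in Ref. [13] cannot be replaced by superpolynomial decay.

There is no conflict with Kotani's theorem. Predictability from the entire past is compatible with mixing, and the linear sequence $u_n$ already has both properties when $\mathcal K$ vanishes on an interval.

### 6.2 Mirror energies

The Born formula is even in $E$, while Eq. (2.2) excludes pairs $\pm E$. This restriction reflects a real obstruction.

Let $q=2\mu\ne\pi$ and $g(q)=0$. Suppose that $g(p_1)g(p_2)\ne0$ for some $p_1+p_2=q$. After a small change of $p_1$, none of $2p_1$, $2p_2$, $p_1-p_2$ equals $\pm q$ modulo $2\pi$. Take the realization $\alpha_n\propto\cos p_1n+\cos p_2n$, so that
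$$u_n=2c_1\cos p_1n+2c_2\cos p_2n,\qquad c_1c_2\neq0 .$$

Assume that some real potential $\epsilon_n=\sigma u_n+O(\sigma^2)$ supports waves with $w_n=O(\sigma)$ at both $E$ and $-E$. Conjugating the map at $-E$ and expanding Eq. (2.7), we obtain two sequences $y^\pm_n=O(\sigma)$ with
$$e^{-iq}y^\pm_{n+1}=y^\pm_n+\epsilon_n\pm i\chi\epsilon_n(\epsilon_n+2y_n^\pm)+O(\sigma^3). \tag{6.1}$$

Let $Y_n$ be the solution of $e^{-iq}Y_{n+1}=Y_n+u_n$ with frequencies $\pm p_1,\pm p_2$. The sequences $e^{-iqn}(y^\pm_n-\sigma Y_n)$ are bounded and have increments $O(\sigma^2)$. Neither $p_1$ nor $p_2$ vanishes modulo $2\pi$, since $g(q)=0$, so the partial sums of $u_n$ are bounded. By summation by parts, the average of $e^{-iqn}u_n(y_n^\pm-\sigma Y_n)$ over $n$ is $O(\sigma^2)$.

Subtracting the two equations (6.1), multiplying by $e^{-iqn}$ and averaging, we find that
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^Ne^{-iqn}u_n(u_n+2Y_n)=\frac{ic_1c_2\sin\mu}{\sin(p_1/2)\sin(p_2/2)}$$
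must be $O(\sigma)$. It is a nonzero constant, which is a contradiction for small $\sigma$. Under the stated condition on $g$, therefore, no correction of order $\sigma^2$ produces the waves of Section 4 at both energies for all realizations.

Two further limitations should be noted. Discontinuous power spectra are excluded by Eq. (2.3). Also, localization here means a positive Lyapunov exponent; we have not proved that the spectrum outside the windows is pure point.

### 6.3 Kronig-Penney model: Amplitude disorder

Consider delta-barriers with unit spacing and amplitudes $U_0+\epsilon_n$, where $U_0>0$. At energy $k^2$ this model reduces to Eq. (2.1) with the potential $-\epsilon_n\sin k/k$ [4]. The wave number $\mu$ is replaced by the Bloch phase $\gamma$, defined by
$$2\cos\gamma=2\cos k+U_0\,\frac{\sin k}k .$$

Fix one allowed band and let $\gamma\in I$. There $\sin k/k$ is a smooth nonvanishing function of $\gamma$. Section 3 used only that $\chi$ is smooth, real and odd, so we may take $\chi(2\gamma)=-\sin k/(2k\sin\gamma)$. Sections 4 and 5 work at a fixed energy, where the extra factor merely rescales the potential. Under the assumptions of statement (C), we obtain random amplitudes for which
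$$\lambda=\frac{\sigma^2\sin^2k}{8k^2\sin^2\gamma}\,\mathcal K(2\gamma)\,\bigl[1+O(\sigma)\bigr] \tag{6.2}$$
uniformly for $\gamma\in I$. The model used to describe the microwave experiment [3] thus also admits true mobility edges.
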